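\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\ddc}{\mathrm{dd}^c}
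\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\can}{\mathrm{can}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}

\title{Crepant correspondences and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a complex projective log canonical pair $(X,\Delta)$ with standard coefficients and $K_X+\Delta$ ample.
We show that it is the Baily--Borel compactification of an arithmetic quotient of a bounded symmetric domain exactly when it has a crepant self-correspondence with a Zariski-dense orbit.
This carries the commensurator criterion of Margulis, and Mochizuki's theorem on hyperbolic curves, over to singular pairs of any dimension.
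In general, a finite cover of $(X,\Delta)$ is the product of a Shimura variety and a pair with finitely many crepant self-correspondences, whose total degree obeys a Hurwitz bound.
The proof rests on a description of the local Killing fields of the singular K\"ahler--Einstein metric.
\end{abstract}

\maketitle

\section{Introduction}

The uniformization problem asks how the quotients of bounded symmetric domains can be recognized among algebraic varieties.
For manifolds with ample canonical divisor, Yau~\cite{Yau77} and Simpson~\cite{Sim88} gave answers involving Chern classes, while Catanese and Di~Scala~\cite{CDS13} used holomorphic tensors.
Since canonical models are singular, much recent work extends these criteria to klt spaces.
This was done for the ball in~\cite{GKPT19}, and by Graf and Patel for the polydisc and for tube domains~\cite{GP25a, GP25b}.
See also~\cite{CF26} for orbifold quotients of domains without ball factors.
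Each of these criteria is adapted to the domains in question, and none of them separates arithmetic lattices from non-arithmetic ones.

A different approach goes back to Piatetski-Shapiro and Shafarevich~\cite{PSS66}.
Arithmetic quotients carry a large supply of Hecke correspondences, and one may hope that this property alone singles them out.
If the variety is \emph{already known} to be locally symmetric, this is the commensurator criterion of Margulis~\cite{Mar91}.
Hyperbolic curves are always locally symmetric, and Mochizuki~\cite{Moc98} deduced that a hyperbolic curve with an \'etale self-correspondence preserving no nonconstant rational function is a Shimura curve, cf.~\cite{Kri18}.

In higher dimensions, the symmetric domain itself has to be produced from the correspondences.
For \'etale correspondences of projective manifolds with ample canonical divisor, this can be done with the splitting theorem of Nadel and Frankel~\cite{Nad90, Fra95}, in the spirit of the work of Farb and Weinberger on hidden symmetries~\cite{FW08}.
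That setting excludes both singular canonical models and non-compact Shimura varieties.
The purpose of this article is to prove the characterization in a class which contains them.

\subsection*{Main result}

By a \emph{stable pair} we mean a normal projective log canonical pair $(X,\Delta)$ with $K_X+\Delta$ ample, whose coefficients are of the form $1-\frac1m$ or $1$.
The Baily--Borel compactification of an arithmetic quotient $\cD/\Gamma$, with its natural boundary, is a stable pair.
We call it a \emph{Shimura pair}.
An irreducible correspondence $Z\subset X\times X$ is \emph{crepant} if the two pullbacks of $K_X+\Delta$ to its normalization agree.
For $X$ smooth and $\Delta=0$, this says that the two projections have the same ramification divisor, which is Voisin's notion of a $K$-isocorrespondence~\cite{Voi04}.
Section~\ref{sec notation} contains the precise definitions.

\begin{bigthm}[Characterization of Shimura varieties] \label{thmA}
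For a stable pair $(X,\Delta)$, the following conditions are equivalent:
\begin{enumerate}
\item\label{A1} The pair $(X,\Delta)$ is a Shimura pair.
\item\label{A2} Some crepant self-correspondence of $(X,\Delta)$ has a Zariski-dense orbit.
\item\label{A3} Every rational function on $X$ that is invariant under all crepant self-correspondences is constant.
\end{enumerate}
\end{bigthm}

The criterion is the same for all domains, balls included, and for compact and non-compact quotients.
It involves no hypothesis on Chern classes, tensors or the fundamental group.

\subsection*{The splitting theorem}

Theorem~\ref{thmA} is deduced from a description of the correspondences of an arbitrary stable pair.
A \emph{cover} is a finite crepant morphism of stable pairs.
If $\Delta=0$, this is just a quasi-\'etale cover.

\begin{bigthm}[Arithmetic splitting] \label{thmB}
Every stable pair has a cover of the form $(S,\Delta_S)\times(Y,\Delta_Y)$, where $(S,\Delta_S)$ is a Shimura pair and $(Y,\Delta_Y)$ is a stable pair with only finitely many crepant self-correspondences.
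Each crepant self-correspondence of this cover is the product of a Hecke correspondence of $S$ and a crepant self-correspondence of $Y$.
\end{bigthm}

Either factor may be a point.
The link to differential geometry is that a correspondence is crepant if and only if its branches are isometries of the K\"ahler--Einstein metric.
Conversely, local isometries are algebraic unless there is an evident obstruction.

\begin{bigthm}[Algebraicity of local isometries] \label{thmC}
Let $h$ be a germ of biholomorphism between stable pairs $(X_1,\Delta_1)$ and $(X_2,\Delta_2)$, at smooth points off the boundaries, which preserves the K\"ahler--Einstein volume forms.
Assume that $(X_1,\Delta_1)$ is klt, and that none of its covers has a positive-dimensional factor with locally symmetric K\"ahler--Einstein metric.
Then $h$ is a branch of a crepant correspondence.
\end{bigthm}

The metric is in general incomplete, so local isometries cannot be assembled from the outset into a group acting on a covering space.
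We work with the local system of Killing fields instead.
Nadel~\cite{Nad90} used the semistability of the tangent bundle to prove that the Killing algebra is semisimple, and Frankel~\cite{Fra95} obtained the symmetric factor from harmonic maps; see~\cite{CT23} for a version for regular foliations.
Here we apply semistability to the filtration by order of vanishing.
This yields the symmetric factor directly (Theorem~\ref{local splitting}), and it only requires information on the metric in codimension one.
The remaining difficulty is to show that this factor is complete.
At klt points we use Braun's theorem on local fundamental groups~\cite{Bra21}.
At the other points, we use that crepant correspondences preserve the distance to the non-klt locus.

\subsection*{Applications}

For smooth varieties, ampleness may be replaced by bigness, and one obtains a statement about the variety itself.

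\begin{cor}[Manifolds of general type] \label{cor general type}
A projective manifold of general type has a crepant self-correspondence without nonconstant invariant rational functions if and only if it is a crepant resolution of $\cD/\Gamma$, for a cocompact arithmetic lattice $\Gamma\subset\Aut(\cD)$ acting freely in codimension one.
\end{cor}

Automorphisms are crepant correspondences of degree one.
Thus the next statement extends the bounds of Hurwitz and of Hacon--McKernan--Xu~\cite{HMX13} from automorphisms to correspondences.
Its proof uses the volume bound of~\cite{HMX14}.

\begin{cor}[Hurwitz bound] \label{cor hurwitz}
For each $n$ there is a constant $c_n$ with the following property.
Let $(X,\Delta)$ be an $n$-dimensional stable pair, no cover of which has a positive-dimensional Shimura factor.
Then there is a cover $(X,\Delta)\to(X_0,\Delta_0)$ such that the crepant self-correspondences $Z$ of $(X,\Delta)$ are exactly the components of $X\times_{X_0}X$, and
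\[ \sum_Z \deg Z \le c_n\cdot(K_X+\Delta)^n. \]
\end{cor}

In particular, a single crepant correspondence of large degree forces a Shimura factor.
Finally, since the criterion of Theorem~\ref{thmA} is algebraic, it gives a new proof of Kazhdan's theorem~\cite{Kaz83}, including the non-compact case.

\begin{cor}[Kazhdan] \label{cor kazhdan}
The conjugate of a Shimura pair by any $\sigma\in\Aut(\C/\Q)$ is a Shimura pair.
\end{cor}

\section{Notation and conventions} \label{sec notation}

Varieties are irreducible and defined over $\C$.
For singularities of pairs we follow~\cite{KM98}.
Isometries of K\"ahler manifolds are always holomorphic, and Killing fields are always assumed to preserve the complex structure.
``K\"ahler--Einstein'' means $\Ric\omega=-\omega$, and $\ddc=i\partial\overline\partial$.

\begin{dfn}[Stable pairs and covers]
A \emph{stable pair} consists of a normal projective variety $X$ and a divisor $\Delta=\sum(1-\frac1{m_i})\Delta_i$, with $m_i\in\{2,3,\dots,\infty\}$, such that $(X,\Delta)$ is log canonical and $K_X+\Delta$ is ample.
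We set $X^\circ=X_\reg\setminus\Supp\Delta$ and write $\Nklt(X,\Delta)$ for the non-klt locus.
A \emph{cover} is a finite surjective morphism $f\colon(X',\Delta')\to(X,\Delta)$ of stable pairs with $K_{X'}+\Delta'=f^*(K_X+\Delta)$.
\end{dfn}

By purity and~\cite[Prop.~5.20]{KM98}, covers correspond to the connected finite \'etale covers of $X^\circ$ whose ramification indices over $\Delta_i$ divide $m_i$ whenever $m_i<\infty$.
In particular, the Galois closure of a cover is a cover.

\begin{dfn}[Correspondences]
A \emph{correspondence} between $n$-dimensional pairs $(X_1,\Delta_1)$ and $(X_2,\Delta_2)$ is an $n$-dimensional subvariety $Z\subset X_1\times X_2$ dominating both factors.
Let $p_i\colon Z^\nu\to X_i$ be the projections from the normalization, and set $\deg Z=\deg p_1$.
Pulling back rational pluricanonical forms defines divisors $B_i$ with
\[ K_{Z^\nu}+B_i=p_i^*(K_{X_i}+\Delta_i). \]
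We say that $Z$ is \emph{crepant} if $B_1=B_2$.
The \emph{orbits} of a self-correspondence are the classes of the equivalence relation it generates.
A rational function $f$ is \emph{invariant} if $f\circ p_1=f\circ p_2$.
\end{dfn}

If $Z$ is crepant and the pairs are stable, then $p_1$ and $p_2$ are finite, because the two pullbacks agree and their sum is ample.
A \emph{branch} of $Z$ is a germ of biholomorphism from $X_1^\circ$ to $X_2^\circ$ whose graph lies in $Z$.
A germ is \emph{algebraic} if it is a branch of some correspondence.
This property is stable under composition, inversion and analytic continuation.

\begin{dfn}[Shimura pairs]
Let $\cD$ be a bounded symmetric domain and $\Gamma\subset\Aut(\cD)$ an arithmetic lattice, possibly reducible and possibly with torsion.
The associated \emph{Shimura pair} is the Baily--Borel compactification~\cite{BB66} of $\cD/\Gamma$, where the $m_i$ are the ramification indices of $\cD\to\cD/\Gamma$, and $m_i=\infty$ for divisors at infinity.
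For $g$ in the commensurator of $\Gamma$, the \emph{Hecke correspondence} $Z_g$ is the closure of the image of $z\mapsto(z,gz)$.
\end{dfn}

We recall from~\cite[Thm.~3.1, Prop.~3.4]{Mum77} that for neat $\Gamma$, the log canonical bundle of a smooth toroidal compactification is the pullback of the ample automorphic bundle, and that the invariant metric on it and its inverse grow at most like a power of a logarithm.
Consequently, Shimura pairs are stable, their non-klt locus is the locus at infinity, subgroups of finite index give covers, and Hecke correspondences are crepant.

We will use three facts about a lattice $\Gamma$ in the identity component $\Aut^\circ(\cD)$.
\begin{itemize}
\item It is Zariski dense in the adjoint representation, and it has finite index in its normalizer (Borel, see~\cite[Ch.~V]{Rag72}).
\item It is contained in only finitely many lattices~\cite{Wan67}.
\item It is arithmetic if and only if its commensurator is dense (\cite[Ch.~IX]{Mar91}, applied to each irreducible factor).
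\end{itemize}

\section{The K\"ahler--Einstein metric of a stable pair}

This section shows how crepant correspondences and product decompositions can be read off from the metric.

\begin{setup} \label{setup moderate}
Let $A$ be an ample $\Q$-divisor on a normal projective variety $X$, and let $U\subset X_\reg$ be a dense Zariski-open set with an identification $A|_U=K_U$.
For $m$ sufficiently divisible, fix a Fubini--Study metric $|\cdot|_0$ on $mA$, with curvature $m\omega_0$, and sections $s_j$ of $mA$ with common zero set $X\setminus U$.
Set $\psi=\frac1m\log\sum|s_j|_0^2$, scaled so that $\psi\le0$.
Note that $\omega_0+\ddc\psi\ge0$.

A K\"ahler--Einstein metric $\omega$ on $U$ induces a norm $|\cdot|$ on pluricanonical forms.
If we write $|\cdot|^2=e^{-m\phi}|\cdot|_0^2$ on $mK_U$, then $\omega=\omega_0+\ddc\phi$.
We call $\omega$ \emph{moderate} if for each $\eps>0$ there is a constant $C_\eps$ such that
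\[ |\phi|\le-\eps\psi+C_\eps. \]
This does not depend on the choices, and it persists when $U$ is shrunk.
\end{setup}

\begin{lem} \label{uniqueness}
There is at most one moderate K\"ahler--Einstein metric on $U$.
\end{lem}

\begin{proof}
Two such metrics satisfy $\omega_1^n=e^{\phi_1-\phi_2}\omega_2^n$.
For $0<\eps<1$, the function $F=\phi_1-(1-\eps)\phi_2-\eps\psi$ tends to $+\infty$ along $X\setminus U$.
At a minimum point we have $\omega_1\ge(1-\eps)\omega_2$, hence $\phi_1-\phi_2\ge n\log(1-\eps)$.
Since $\phi_2-\psi\ge-C_1$, it follows that $F\ge n\log(1-\eps)-\eps C_1$ on all of $U$.
Letting $\eps\to0$ gives $\phi_1\ge\phi_2$, and we conclude by symmetry.
\end{proof}

For a stable pair we take $A=K_X+\Delta$.
Berman and Guenancia~\cite{BG14} construct a K\"ahler--Einstein metric $\omega$ on $X^\circ$ whose potential $\phi$ is $\omega_0$-plurisubharmonic on $X$ and has full Monge--Amp\`ere mass.
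It has finite volume and, being Einstein, it is real-analytic.
We will need the following essentially known properties.

\begin{prp} \label{boundary}
The metric $\omega$ is moderate.
Near a smooth point of $X$ at which $\Supp\Delta=\Delta_i=\{z_1=0\}$, the following holds.
\begin{enumerate}
\item If $m_i<\infty$, then $\omega$ extends to a smooth metric on the chart $z_1=w^{m_i}$.
\item If $m_i=\infty$, then $\omega$ has bounded curvature, and it is uniformly equivalent to $|dz_1|^2/(|z_1|\log|z_1|)^2+\sum_{j>1}|dz_j|^2$.
\end{enumerate}
\end{prp}

\begin{proof}
As $\phi$ is bounded above, we only need a lower bound.
Take a log resolution $\pi\colon W\to X$ obtained by blowing up over $X\setminus X^\circ$, and let $E_j=\{\sigma_j=0\}$ be the components of the snc divisor $W\setminus X^\circ$.
There are $a_j>0$ such that $\pi^*A-\sum a_jE_j$ is ample.
So for suitable metrics, $\pi^*\omega_0+\ddc\sum a_j\log|\sigma_j|^2$ is the restriction to $X^\circ$ of a K\"ahler form $\omega_W$.
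Since the pair is log canonical, the equation for $\phi$ reads $(\pi^*\omega_0+\ddc\phi)^n=e^\phi\mu$, with $\mu\le C\prod|\sigma_j|^{-2}\omega_W^n$.
Given $0<\eps<1$, pick $0<\beta<\min_j\{1,\eps a_j\}$ and set
\[ u=\eps\sum a_j\log|\sigma_j|^2+\eta\sum|\sigma_j|^{2\beta}-C'. \]
For small $\eta>0$, the form $\pi^*\omega_0+\ddc u$ dominates a cone metric of angle $2\pi\beta$, so its volume form is at least $c\prod|\sigma_j|^{2\beta-2}\omega_W^n$.
For large $C'$, this exceeds $e^u\mu$.
The comparison principle~\cite[Cor.~2.3]{BEGZ10} gives $\int_{\{\phi<u\}}e^u\mu\le\int_{\{\phi<u\}}e^\phi\mu<\infty$.
Hence $\phi\ge u$, and $\omega$ is moderate.

By~\cite[Thm.~B]{GW16}, on the snc locus $\omega$ is locally uniformly equivalent to the model metric with cone angles $2\pi/m_i$ and cusps.
Pull it back to the chart $z_1=w^{m_i}$ in case~(1), and to the standard quasi-coordinate charts of the cusp in case~(2).
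There it is uniformly equivalent to the Euclidean metric.
Thus $v=\log\det(g_{j\bar k})$ is a bounded potential with bounded Laplacian, solving $\det(v_{j\bar k})=e^v$.
The $C^{2,\alpha}$ estimate of~\cite{Wan12} and Schauder theory bound all derivatives of $v$ in the interior.
This proves (1) and~(2).
\end{proof}

\begin{lem} \label{crepant isometric}
A correspondence between stable pairs is crepant if and only if one of its branches is an isometry.
In this case all its branches are isometries.
\end{lem}

\begin{proof}
Let $U\subset Z^\nu$ be a dense Zariski-open set on which both $p_i$ are \'etale with values in $X_i^\circ$.
If $Z$ is crepant, then Lemma~\ref{uniqueness} with $A=K_{Z^\nu}+B_1$ gives $p_1^*\omega_1=p_2^*\omega_2$.
Conversely, if one branch is an isometry, this equality holds on $U$ by analyticity.
Near a general point of a prime divisor $\{z=0\}\subset Z^\nu$ with coefficient $b_i$ in $B_i$, the density of $p_i^*\omega_i^n$ is $|z|^{-2b_i+o(1)}$, since $\omega_i$ is moderate.
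So $b_1=b_2$.
\end{proof}

In particular, covers are local isometries.
Together with Lemma~\ref{uniqueness} and Mumford's estimate, this shows that the metric of a Shimura pair is induced by the invariant metric of $\cD$.

For a connected K\"ahler manifold $U$, let $R_m(U)$ be the set of holomorphic sections $s$ of $mK_U$ with the following property: there is a nonzero holomorphic pluricanonical form $t$ such that $|t|\,|s|^k$ is bounded for each $k\ge0$.
This is a vector space.

\begin{lem} \label{ring}
Let $(X,\Delta)$ be stable, $U\subset X^\circ$ dense and Zariski open, and $m(K_X+\Delta)$ Cartier.
Then $R_m(U)=\mathrm H^0(X,m(K_X+\Delta))$, and this space contains all sections of $mK_U$ with bounded norm.
Any isometry between such open subsets of two stable pairs extends to an isomorphism of pairs.
\end{lem}

\begin{proof}
If $|s|$ is bounded, then $|s|_0=O(e^{-\eps\psi})$ for all $\eps>0$.
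So $s$ extends over the general points of all divisors, and then to $X$ by normality.
Let $s\in R_m(U)$.
After replacing $t$ by a power, all $ts^k$ extend to $X$.
Hence $s$ is a rational section without poles.
For the reverse inclusion, take for $t$ a section of a multiple of $K_X+\Delta$ that vanishes on $X\setminus U$.
Finally, an isometry identifies the spaces $R_m$.
It therefore extends to an isomorphism of varieties, which is crepant by Lemma~\ref{crepant isometric}.
\end{proof}

\begin{lem} \label{product}
If a dense Zariski-open set $U\subset X^\circ$ is isometric to a product $U_1\times U_2$ of K\"ahler manifolds, then $(X,\Delta)$ is a product of stable pairs $(X_i,\Delta_i)$, and $U_i$ is a Zariski-open subset of $X_i^\circ$ with its K\"ahler--Einstein metric.
\end{lem}

\begin{proof}
Choose $m$ with $m(K_X+\Delta)$ very ample.
Clearly $R_m(U_1)\otimes R_m(U_2)\subset R_m(U)$.
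If $s\in R_m(U)$, then $s(\cdot,y)\in R_m(U_1)$ and $s(x,\cdot)\in R_m(U_2)$ for $x,y$ in dense open sets, namely whenever $t$ does not vanish on the slice.
So both spaces are nonzero, hence finite-dimensional.
Pick general points $x_a$ whose evaluation maps form a basis of $R_m(U_1)^*$, with dual basis $e_a$.
Then $s=\sum e_a\otimes s(x_a,\cdot)$, so the inclusion is an equality.

The embedding of $X$ by $|m(K_X+\Delta)|$ thus restricts on $U$ to the Segre product of two maps defined on $U_1$ and $U_2$.
Taking Zariski closures gives $X=X_1\times X_2$, with $U_i$ Zariski open in $X_i$.
Each component of $\Delta$ avoids $U$, so it is pulled back from a factor.
Restricting to $X_1\times U_2$ and to its slices shows that $(X_1,\Delta_1)$ is stable and that the metric of $U_1$ is moderate.
The same holds for $X_2$, and Lemma~\ref{uniqueness} identifies the metrics.
\end{proof}

\section{Killing fields of the K\"ahler--Einstein metric}

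Fix a stable pair $(X,\Delta)$ and write $M=X^\circ$.
By a theorem of Nomizu~\cite{Nom60}, a germ of Killing field on a real-analytic Riemannian manifold can be continued along every path.
So these germs form a local system $\frg$ of real Lie algebras on $M$.

\begin{thm}[Local splitting] \label{local splitting}
Let $\frh\subset\frg$ be a local system of Lie subalgebras.
Then there is a bounded symmetric domain $\cD$, possibly a point, such that $M$ is locally isometric to the product of an open subset of $\cD$ and a K\"ahler manifold, and $\frh$ is the algebra $\Lie\Aut(\cD)$ acting on the first factor.
\end{thm}

The proof takes four steps.

\subsection*{Step 1: Filtration by order of vanishing}

Let $V=\frh\otimes_\R\sO_M$.
An element $\xi\in V_x=\frh_x\otimes\C$ is the sum of a holomorphic field $\xi'$ of type $(1,0)$ and an antiholomorphic field $\xi''$ of type $(0,1)$.
Since $\nabla\xi$ is skew, $\nabla\xi''$ is minus the transpose of $\nabla\xi'$.
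A Killing field is determined by its $1$-jet, so
\[ \|\xi\|_x^2=|\xi(x)|^2+|\nabla\xi(x)|^2 \]
is a Hermitian metric on $V$.

Taking jets of $\xi'$ gives $\sO_M$-linear maps $V\to\cT_M$ and $V\to J^1\cT_M$.
Let $V_1\supset V_2$ be their kernels.
Off a proper analytic subset, on an open set $M'$, these maps have constant rank.
The value of $\xi'$, its linear part and the trace of its quadratic part define holomorphic maps
\[ a_0\colon V/V_1\to\cT_M,\qquad a_1\colon V_1/V_2\to\End\cT_M,\qquad a_2\colon V_2\to\Omega_M^1. \]
The first two are injective by construction.
To compute the third one, set $v=\log\det(g_{j\bar k})$, so that $v_{j\bar k}=g_{j\bar k}$.
Since $\xi$ preserves the volume form,
\[ \sum_j\partial_j\xi'^{\,j}+\sum_k\partial_{\bar k}\xi''^{\,\bar k}+\xi'(v)+\xi''(v)=0. \]
Apply $\partial$ at a point $x$ where the $1$-jet of $\xi'$ vanishes.
The second and third terms contribute nothing, and we find
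\begin{equation} \label{a2}
a_2(\xi)=-\sum g_{j\bar k}\,\xi''^{\,\bar k}(x)\,dz_j.
\end{equation}
If this vanishes, so does the $1$-jet of $\xi$.
Hence $a_2$ is injective on the fibres over $M'$.

Let $r,l,k$ be the ranks of $V/V_1$, $V_1/V_2$, $V_2$, and let $\sG\subset\cT_{M'}$ be the image of $a_0$.
As $V_x$ is stable under conjugation, $\xi''(x)$ lies in $\overline{\sG_x}$.
We obtain an injection
\begin{equation} \label{injection}
V_{2,x}\hookrightarrow\overline{\sG_x},\quad\xi\mapsto\xi''(x),\qquad\text{and so}\quad k\le r.
\end{equation}
The determinants of the $a_i$ combine, in codimension one and hence everywhere, to a nonzero holomorphic map
\[ \tau\colon\det V\longrightarrow\sE:=\textstyle\bigwedge^r\cT_M\otimes\bigwedge^l\End\cT_M\otimes\bigwedge^k\Omega^1_M. \]
By~\eqref{a2}, all three maps $a_i$ have bounded operator norm.
Thus $\tau$ has bounded norm as well.

\subsection*{Step 2: Behaviour along $\Delta$}

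The rank one local system $\Lambda=(\det\frh)^{\otimes2}$ has positive real monodromy.
We claim that near a general point of $\Delta_i$, its monodromy is trivial and its flat sections have norm $O(|\log|z_1||^C)$.

If $m_i<\infty$, then by Proposition~\ref{boundary} and Nomizu's theorem, all Killing germs extend to the whole chart $z_1=w^{m_i}$.
So they are bounded, and the local monodromy of $\frg$ has order dividing $m_i$.
If $m_i=\infty$, the curvature $R$ is bounded.
The Killing identity $\nabla_u\nabla\xi=R(u,\xi)$ shows that along a path of length $\ell$, the norm $\|\xi\|$ changes by a factor of at most $e^{C\ell}$.
There are arbitrarily short loops around $\Delta_i$, and the distance to a base point is $O(\log|\log|z_1||)$.
The claim follows in both cases.

\subsection*{Step 3: Semistability}

Choose a finite Galois morphism $\gamma\colon\widehat X\to X$ from a normal variety, with ramification index $m_i$ over $\Delta_i$ if $m_i<\infty$ and index one if $m_i=\infty$.
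It may be branched elsewhere, cf.~\cite[Sec.~2]{GT22}.
The orbifold tangent sheaf $\widehat\cT$ is the reflexive sheaf on $\widehat X$ that equals $\gamma^*\cT_M$ over $M$, and is generated by $z_1^{1-1/m_i}\partial_1,\partial_2,\dots,\partial_n$ over a general point of $\Delta_i$.
By~\cite[Thm.~C]{GT22}, it is semistable with respect to $\gamma^*(K_X+\Delta)$.
Its slope $\mu$ is negative.
Let $\widehat\sE$ be the reflexive sheaf obtained from $\widehat\cT$ in the way $\sE^{\otimes2}$ is obtained from $\cT_M$.
It is semistable of slope $2(r-k)\mu$.

By Step~2, $\Lambda$ extends over the general points of $\Delta$, and the coefficients of $\tau^{\otimes2}$ in the above frames grow at most like a power of a logarithm.
They therefore extend holomorphically.
So off a subset of codimension two in $\widehat X$, we have a nonzero holomorphic map from a flat line bundle to $\widehat\sE$.
Meromorphic functions extend over such subsets, so the saturation of the image is an algebraic subsheaf $\sL\subset\widehat\sE$ of rank one.
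On a general complete intersection curve, $\sL$ receives a nonzero map from a line bundle of degree zero.
Hence
\[ 0\le\mu(\sL)\le2(r-k)\mu. \]
Combined with~\eqref{injection}, this gives $k=r$.

\subsection*{Step 4: Conclusion}

The map~\eqref{injection} is now bijective.
Given $x\in M'$ and $w\in\sG_x$, choose $\xi\in V_{2,x}$ with $\xi''(x)=\overline w$.
Then the real field $\eta=\xi+\overline\xi\in\frh_x$ satisfies
\[ \eta'(x)=w\qquad\text{and}\qquad\nabla\eta(x)=0. \]
So $\sG$ has a local frame whose covariant derivative vanishes at $x$.
As $x$ is arbitrary, $\sG$ is parallel on $M'$.
The orthogonal projection onto $\sG$ is then holomorphic and bounded, and it extends to a parallel projection on $M$.

By the local de Rham theorem, $M$ is locally a product $N_1\times N_2$ with $\cT_{N_1}=\sG$.
The fields in $\frh$ are tangent to $N_1$, and by the Killing equation they are constant along $N_2$.
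For $\eta$ as above, $\nabla_\eta R$ agrees at $x$ with the Lie derivative of $R$ along $\eta$, which is zero.
Thus $N_1$ is locally Hermitian symmetric.
Its Ricci curvature is negative, so it is modelled on a bounded symmetric domain $\cD$.
The algebra $\frh_x\subset\Lie\Aut(\cD)$ contains all infinitesimal transvections at $x$, and these generate $\Lie\Aut(\cD)$. \qed

\section{From local to global splitting}

We keep the notation of the previous section.
Our first aim is to attach a system of Killing fields to the crepant correspondences.

\begin{lem} \label{discrete}
Let $N$ be a real-analytic K\"ahler manifold without nonzero germs of Killing fields.
Then each point of its unitary frame bundle has a neighbourhood in which no two distinct frames are related by a germ of isometry.
\end{lem}

\begin{proof}
The components of $R,\nabla R,\nabla^2R,\dots$ are functions on the frame bundle that are invariant under isometries.
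A tangent vector annihilating all of them is a Killing generator in the sense of~\cite{Nom60}, and by loc.~cit.\ it is the $1$-jet of an infinitesimal Riemannian isometry $\xi$.
The Lie derivative of the complex structure along $\xi$ is parallel and vanishes at one point, so it is zero.
Hence $\xi=0$.
Therefore finitely many of these functions define an immersion near any given frame.
\end{proof}

\begin{setup} \label{setup P}
Let $\cP$ be one of the following sets of germs of isometries of $M$:
\begin{enumerate}
\item[(a)] the algebraic ones, that is, the branches of crepant self-correspondences, or
\item[(b)] all of them. In this case we assume that $(X,\Delta)$ is klt.
\end{enumerate}
For small $\xi\in\frg_x$, we write $\exp\xi$ for its time one flow near $x$.
\end{setup}

\begin{lem} \label{closure}
There is a local system of subalgebras $\frh\subset\frg$ such that for all $x\in M$:
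\begin{enumerate}
\item\label{cl1} If the $1$-jets of $h_j\in\cP$ converge to that of the identity at $x$, then for large $j$ we have $h_j=\exp\xi_j$, with $\xi_j\in\frh_x$ tending to zero.
\item\label{cl2} The $\xi\in\frh_x$ with $\exp\xi\in\cP$ are dense in a neighbourhood of zero.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem~\ref{local splitting} to $\frg$.
Near $x$, it identifies $M$ with an open subset of $\cD_0\times N$, where $N$ has no Killing germs.
Isometries preserve $\frg$, so they respect this splitting.
By Lemma~\ref{discrete}, one whose $1$-jet is close to the identity has the form $(g,\id)$, with $g$ close to $1\in\Aut(\cD_0)$.

Let $\Omega$ be a small symmetric open neighbourhood of $1$, and set $H=\{g\in\Omega\mid(g,\id)\in\cP\}$.
If $g_1,g_2\in H$ and $g_1g_2^{-1}\in\Omega$, then $g_1g_2^{-1}\in H$.
By the local form of Cartan's theorem~\cite[Ch.~III, \S8.2, Thm.~2]{Bou72}, the closure of $H$ in $\Omega$ is a local Lie subgroup.
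Its Lie algebra $\frh_x$ satisfies \eqref{cl1} and~\eqref{cl2}.

These properties show that $\frh_x$ is spanned by the sufficiently small $\xi\in\frg_x$ with $\exp\xi\in\cP$.
If such a $\xi$ is small enough, its flow can be continued along any given compact path, and the continuation stays in $\cP$.
So the $\frh_x$ form a local system.
\end{proof}

The last description also shows that $\frh$ is preserved by $\cP$ and is compatible with covers.
In case~(b) we have $\frh=\frg$.

\begin{lem} \label{finite}
If $\frh=0$ in case~\textup{(a)}, then $(X,\Delta)$ has only finitely many crepant self-correspondences.
\end{lem}

\begin{proof}
The unitary frame bundle $P$ of $M$ has finite volume.
By Lemma~\ref{closure}\eqref{cl1}, there is a nonempty open set $O\subset P$ containing no two distinct frames related by $\cP$.
Given distinct crepant self-correspondences $Z_1,\dots,Z_N$, choose measurably a branch of each at almost every point.
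This defines $N$ piecewise isometric maps $O\to P$, up to null sets.
They are injective with disjoint images, by the choice of $O$ and because an isometry is determined by its effect on one frame.
Hence $N\cdot\vol(O)\le\vol(P)$.
\end{proof}

\begin{thm}[Global splitting] \label{global splitting}
In Setup~\ref{setup P}, there is a cover of $(X,\Delta)$ of the form $(S,\Delta_S)\times(Y,\Delta_Y)$, where $S^\circ$ is isometric to $\cD/\Gamma_0$ for a torsion-free lattice $\Gamma_0\subset\Aut^\circ(\cD)$, and $\frh$ pulls back to $\Lie\Aut(\cD)$.
\end{thm}

\subsection*{Step 0: Removing torsion}

Theorem~\ref{local splitting} provides a developing map $\delta\colon\widetilde M\to\cD$, equivariant for a representation $\rho\colon\pi_1(M)\to\Aut(\cD)$.
We call the leaves of the factor $\cD$, and paths in them, \emph{horizontal}.
The adjoint representation of $\Aut(\cD)$ is faithful, and $\mathrm{Ad}\circ\rho$ is the monodromy of $\frh$.
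So if $m_i<\infty$, the image under $\rho$ of a small loop around $\Delta_i$ has order dividing $m_i$.
By Selberg's lemma, after passing to a cover we may assume that the image of $\rho$ is torsion-free and contained in $G:=\Aut^\circ(\cD)$.
Then $\rho$ kills these loops.

\subsection*{Step 1: The distance to the non-klt locus}

For $x\in M$, let $d(x)\in(0,\infty]$ be the infimum of the lengths of the paths $[0,1)\to M$ that start at $x$ and accumulate at some point of $\Nklt(X,\Delta)$.
The function $d$ is either identically infinite, as in case~(b), or $1$-Lipschitz.
We claim that it is constant on horizontal leaves.
By Lemma~\ref{closure}\eqref{cl2}, it suffices to show that $d\circ h=d$ for each branch $h$ of a crepant self-correspondence $Z$.

Under the finite maps $p_i$, log discrepancies get multiplied by ramification indices, see~\cite[proof of Prop.~5.20]{KM98}.
Hence
\[ p_1^{-1}\Nklt(X,\Delta)=\Nklt(Z^\nu,B_1)=p_2^{-1}\Nklt(X,\Delta). \]
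Let $U\subset M$ be a dense Zariski-open set such that both $p_i$ are \'etale on $p_1^{-1}(U)$, with values in $M$.
A path as above starting at $x\in U$ can be moved into $U$, keeping its accumulation points and changing its length arbitrarily little.
Lift it by $p_1$ and project it by $p_2$.
The new path starts at $h(x)$, has the same length, and accumulates at $\Nklt(X,\Delta)$.
So $d(h(x))\le d(x)$, and the claim follows by continuity and symmetry.

\subsection*{Step 2: Completeness}

We show that every smooth path $[0,1]\to\cD$ has a horizontal lift with any given initial point.
Otherwise there is a horizontal path $c\colon[0,t_0)\to M$ of finite length that cannot be continued.
It accumulates at some point $x_0\in X$ as $t\to t_0$.
If $x_0\in\Nklt(X,\Delta)$, then $d(c(t))\to0$, contradicting Step~1.

So $x_0$ is a klt point.
By~\cite{Bra21}, it has a small neighbourhood $B$ such that $\pi_1(B_\reg)$ is finite.
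By Step~0, the restriction of $\rho$ to $\pi_1(B\cap M)$ factors through this group, and so it is trivial.
Therefore $\delta$ and the fields in $\frh$ are single-valued on $B\cap M$.
Being bounded, $\delta$ extends to $B$, and by the maximum principle it still takes values in the convex domain $\cD$.

Let $\xi$ be a section of $\frh$ over $B\cap M$.
It extends to a rotation invariant field on each chart $z_1=w^{m_i}$.
So $\xi'$ extends over the general points of $\Delta$, and it is tangent to $\Delta$ there.
By normality, it extends to a holomorphic vector field on $B$.
The local flow of this field~\cite{Kau65} preserves the singular locus and $\Supp\Delta$, hence it preserves $M$.
Thus $\exp(\xi)x\in M$ is defined for all $\xi$ in a fixed neighbourhood of zero and all $x\in M$ close to $x_0$, and
\[ \delta(\exp(\xi)x)=\exp(\xi)\,\delta(x). \]
As $G$ acts transitively on $\cD$, there is an $r_0>0$ such that for all these $x$, the ball of radius $r_0$ around $\delta(x)$ lifts to the horizontal leaf through $x$.
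Taking $x=c(t)$ for suitable $t$ close to $t_0$, we can continue $c$ after all.

The horizontal foliation is therefore a complete flat connection for $\delta$.
Since $\cD$ is simply connected, we get an isometry $\widetilde M\cong\cD\times N$.
The group $\Gamma=\pi_1(M)$ acts by product maps.

\subsection*{Step 3: Discreteness}

We claim that the image $\Gamma_N$ of $\Gamma$ in the isometry group of $N$ is discrete.
The isometries of $\widetilde M$ that induce germs in $\cP$ form a group.
It contains $\Gamma$ and, by Lemma~\ref{closure}\eqref{cl2}, a dense subgroup of $G\times\{\id\}$.
So if $(g_j,h_j)\in\Gamma$ and $h_j\to\id$, this group contains elements $(g_j',h_j)$ with $g_j'\to1$.
Lemma~\ref{closure}\eqref{cl1} then gives $h_j=\id$ for large $j$.

\subsection*{Step 4: Conclusion}

The isometry group of a connected Riemannian manifold acts properly, even in the incomplete case~\cite[Ch.~I, \S4]{KN63}.
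So some nonempty open set $O\subset N$ is disjoint from all its nontrivial $\Gamma_N$-translates.
Set $\Gamma_0=\Gamma\cap(G\times\{\id\})$.
Then $(\cD/\Gamma_0)\times O$ embeds into $M$, which has finite volume.
Hence $\Gamma_0$ is a lattice in $G$.
It is normalized by $\rho(\Gamma)$, so it has finite index in that group.
Consequently $\rho^{-1}(\Gamma_0)=\Gamma_0\times\ker\rho$ has finite index in $\Gamma$.
The corresponding \'etale cover of $M$ is $(\cD/\Gamma_0)\times(N/\ker\rho)$.
It is unramified over the $\Delta_i$ with $m_i<\infty$, so it defines a cover of $(X,\Delta)$.
This cover splits by Lemma~\ref{product}.
Finally, the open subset $\cD/\Gamma_0\subset S^\circ$ is complete, so it is all of $S^\circ$. \qed

\section{Proof of Theorems~\ref{thmA} and~\ref{thmB}}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Apply Theorem~\ref{global splitting} in case~(a).
An algebraic germ of isometry of $S\times Y$ preserves $\frh$, so it is a product $(h_S,h_Y)$.
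Restricting to general slices shows that both factors are algebraic.
The germ $h_S$ is induced by some $g\in\Aut(\cD)$.
Since it is algebraic, the set $\Gamma_0g\Gamma_0z$ is finite modulo $\Gamma_0$ for very general $z\in\cD$.
The same holds for $g^{-1}$, so $g$ commensurates $\Gamma_0$.

By Lemma~\ref{closure}\eqref{cl2}, the commensurator of $\Gamma_0$ is thus dense in $\Aut^\circ(\cD)$, and $\Gamma_0$ is arithmetic by Margulis' criterion.
Lemma~\ref{ring} identifies $(S,\Delta_S)$ with the Shimura pair of $\Gamma_0$, and $h_S$ with a branch of $Z_g$.
The local system that Lemma~\ref{closure} attaches to $Y$ is contained in $\frh$ and tangent to $Y$, so it vanishes.
Now Lemma~\ref{finite} applies to $Y$.
\end{proof}

The next two statements describe the orbits on the two kinds of factors.

\begin{prp} \label{core}
Suppose that a stable pair $(X,\Delta)$ has only finitely many crepant self-correspondences $Z_1,\dots,Z_N$.
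Then there is a cover $q\colon(X,\Delta)\to(X_0,\Delta_0)$ of degree $d=\sum\deg Z_a$ such that the $Z_a$ are the components of $X\times_{X_0}X$.
\end{prp}

\begin{proof}
Send a general point $x$ to the set of its $d$ images under the $Z_a$.
The closure of the graph of this map is finite over the normal variety $X$, so we get a morphism $X\to\Sym^dX$.
It is finite, because $x$ occurs in its own image.
For general $x$, this image is the equivalence class of $x$ under algebraic germs of isometries.
So the general fibres are exactly these classes.
Let $X_0$ be the normalization of the image, with induced map $q\colon X\to X_0$ of degree $d$.
As $X_0$ is normal, $q$ is universally open.
Hence all components of $X\times_{X_0}X$ dominate $X$, and they are the $Z_a$.

The form $\omega^n$ descends to a Zariski-open subset of $X_0$.
Let $E\subset X$ be a prime divisor, with ramification index $e$ and with coefficient $1-\frac1m$ in $\Delta$, where $m=1$ is allowed.
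Along $q(E)=\{z=0\}$, the descended form has density $|z|^{-2+2/(em)+o(1)}$.
So $em$ depends only on $q(E)$.
Giving $q(E)$ the coefficient $1-\frac1{em}$ defines $\Delta_0$ with $K_X+\Delta=q^*(K_{X_0}+\Delta_0)$.
Taking norms shows that $K_{X_0}+\Delta_0$ is $\Q$-Cartier and ample, and the pair is log canonical by~\cite[Prop.~5.20]{KM98}.
\end{proof}

\begin{lem} \label{hecke}
Let $\Gamma\subset\Aut(\cD)$ be a lattice, $g\in\Aut(\cD)$, and $\Gamma_g=\langle\Gamma,g\rangle$.
There is a $\Gamma_g$-invariant decomposition $\cD=\cD_1\times\cD_2$ such that the closure of $\Gamma_g$ contains $\Aut^\circ(\cD_1)$, and the images of $\Gamma$ and $\Gamma_g$ in $\Aut(\cD_2)$ are lattices.
\end{lem}

\begin{proof}
The Lie algebra of the closure is normalized by $\Gamma$, so it is an ideal by Borel density.
It is thus of the form $\Lie\Aut(\cD_1)$, and the image of $\Gamma_g$ in $\Aut(\cD_2)$ is discrete.
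A discrete projection of a lattice is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
``\eqref{A1} $\Rightarrow$ \eqref{A2}'':
There are finitely many decompositions $\cD=\cD_1\times\cD_2$.
Whenever $\Gamma$ projects to a lattice in $\Aut(\cD_2)$, its intersection with $\Aut^\circ(\cD_2)$ lies in only finitely many lattices.
Choose $g$ in the commensurator of $\Gamma$, very close to $1$ and with nontrivial component in each simple factor.
If $\dim\cD_2>0$, then $g$ projects into none of these lattices.
So in Lemma~\ref{hecke} we have $\cD_1=\cD$, and the orbits of $Z_g$ in $\cD/\Gamma$ are dense.

``\eqref{A2} $\Rightarrow$ \eqref{A3}'':
Suppose that $f$ is nonconstant and invariant under $Z$.
For $t\in\bP^1$, let $F_t$ be the support of the divisor $\{f=t\}$.
These sets cover the normal variety $X$.
As the $p_i$ are finite, $p_1^{-1}(F_t)=p_2^{-1}(F_t)$.
So every orbit of $Z$ lies in some $F_t$.

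``\eqref{A3} $\Rightarrow$ \eqref{A1}'':
Let $S\times Y\to X$ be the cover constructed for Theorem~\ref{thmB}.
If $\dim Y>0$, let $Y\to Y_0$ be as in Proposition~\ref{core}, and pull back a nonconstant rational function from $Y_0$ to $S\times Y$.
It is invariant under all algebraic germs of isometries.
Such germs relate any two points in a general fibre of $S\times Y\to X$.
So the function descends to $X$, where it contradicts~\eqref{A3}.

Hence $Y$ is a point.
Any cover of $S$ is \'etale over $S^\circ=\cD/\Gamma_0$, so after shrinking $\Gamma_0$ we may assume that $S\to X$ is Galois.
The Galois group preserves $S^\circ$.
Its lifts to $\cD$ form a group $\Gamma$ containing $\Gamma_0$ with finite index, and $(X,\Delta)$ is the Shimura pair of $\Gamma$.
\end{proof}

\section{Proof of Theorem~\ref{thmC}}

A map that preserves the volume forms preserves the Ricci forms, so $h$ is an isometry.
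By Theorem~\ref{global splitting} in case~(b), the assumptions on $(X_1,\Delta_1)$ imply $\frg=0$.
It remains to prove the following statement, which needs no klt hypothesis.

\begin{thm}
Let $(X_i,\Delta_i)$, $i=1,2$, be stable pairs and set $M_i=X_i^\circ$.
If $M_1$ has no nonzero germs of Killing fields, then every germ of isometry $h$ from $M_1$ to $M_2$ is a branch of a crepant correspondence.
\end{thm}

\begin{proof}
Given $h$, the local system of Killing fields of $M_2$ vanishes as well.
We first count the germs of isometries, and then take symmetric functions of them.

Let $P_i$ be the unitary frame bundle of $M_i$, with its natural metric.
Let $q\colon P_1\sqcup P_2\to Q$ be the quotient by all germs of isometries.
Two frames are related if and only if all $\nabla^jR$ have the same components in them~\cite[Ch.~VI, Thm.~7.2]{KN63}, so $Q$ is Hausdorff.
The map $q$ is open, and it is locally injective by Lemma~\ref{discrete}.
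Hence $Q$ is a Riemannian manifold and $q$ is locally isometric.
Since $h$ exists, $Q$ is connected.
The function $\nu(z)=\#(q^{-1}(z)\cap P_2)$ is lower semicontinuous, and $\int_Q\nu=\vol(P_2)$ is finite and positive.

In the notation of Setup~\ref{setup moderate} for $M_2$, the function $v=\phi-\psi+C_1\ge0$ is proper, and $\ddc v\le\omega$.
So its Laplacian $\Delta_\omega v$ is bounded above.
The compactly supported Lipschitz functions $\chi_t=\max\{1-v/t,0\}$ increase to $1$ as $t\to\infty$, and
\[ \int_{M_2}|\nabla\chi_t|^2=\frac1t\int_{M_2}\chi_t\,\Delta_\omega v\le\frac Ct\vol(M_2)\longrightarrow0. \]
Pull $\chi_t$ back to $P_2$ and sum over the fibres of $q$.
The resulting functions tend to $\nu$ in $L^1(Q)$, and their gradients tend to zero in $L^1(Q)$.
So $\nu$ is almost everywhere equal to a positive integer $d$.
By semicontinuity, $\nu\le d$ everywhere.
In other words, at each point of $M_1$ there are at most $d$ germs of isometries to $M_2$, and on a dense open set $M'$ there are exactly $d$ of them, say $h_1,\dots,h_d$.

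For $m$ sufficiently divisible, let $s\ne0$ be a section of $m(K_{X_2}+\Delta_2)$ that vanishes on $X_2\setminus M_2$.
Its norm is bounded and tends to zero at infinity in $M_2$.
Define a pluricanonical form $\sigma$ on $M_1$ by
\[ \sigma=\prod_{a=1}^dh_a^*s\quad\text{on }M',\qquad\sigma=0\quad\text{on }M_1\setminus M'. \]
We claim that $\sigma$ is continuous.
Let $x_j\in M'$ converge to $x\in M_1$, with $|\sigma(x_j)|$ bounded away from zero.
Then all $h_a(x_j)$ stay in a compact set.
Choose frames $e_j\to e$ over $x_j\to x$.
Along a subsequence, the $d$ frames $h_a(e_j)$ converge to frames related to $e$.
The limits are distinct, because $q$ is locally injective.
So $x\in M'$, which proves the claim.

By Rad\'o's theorem, a continuous function that is holomorphic off its zero set is holomorphic.
Thus $\sigma$ is holomorphic, nonzero and bounded, hence algebraic by Lemma~\ref{ring}.
In particular, $M'$ contains a dense Zariski-open set.
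On this set, the elementary symmetric functions of the $h_a^*s$ are holomorphic and bounded, so they are algebraic too.
It follows that $h^*(s/s')$ is algebraic over $\C(X_1)$ for any two such sections $s,s'$.
These ratios generate $\C(X_2)$, so $h$ is algebraic.
Lemma~\ref{crepant isometric} finishes the proof.
\end{proof}

\section{Proof of corollaries}

\begin{proof}[Proof of Corollary~\ref{cor general type}]
If $X\to\cD/\Gamma$ is a crepant resolution, take the strict transform of a Hecke correspondence with a dense orbit.

Conversely, let $Z$ be a correspondence on $X$ as in the statement.
The canonical model $X_\can$ exists by~\cite{BCHM10}, and $Z$ induces a correspondence $Z'$ on it.
On a common resolution $a\colon\widetilde X\to X$, $b\colon\widetilde X\to X_\can$ we have $a^*K_X=b^*K_{X_\can}+F$, with $F$ effective and $b$-exceptional.
Choose a resolution $W$ of $Z$ on which both projections lift to morphisms $r_i\colon W\to\widetilde X$.
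The divisor $r_i^*F$ is exceptional over the Stein factorization of $b\circ r_i$.
So for $m$ sufficiently divisible, $m\,r_i^*F$ is the fixed part of $|m\,r_i^*a^*K_X|$.
This linear system does not depend on $i$, since $Z$ is crepant.
Hence $r_1^*F=r_2^*F$, and $Z'$ is crepant.

By Theorem~\ref{thmA}, $(X_\can,0)$ is the Shimura pair of a lattice $\Gamma$.
It is klt and has empty boundary, so $\Gamma$ is cocompact and acts freely in codimension one.
The branches of $Z'$ are algebraic isometries, so $Z'=Z_g$ for some $g$.
In Lemma~\ref{hecke}, the factor $\cD_2$ must be a point.
Otherwise the map from $X_\can$ onto the projective variety $\cD_2/\Gamma_g$ would provide invariant functions.
Therefore \emph{every} orbit of $Z'$ is dense.

Set $\Sigma=b(\Supp F)$.
The finite projections $p_i\colon Z'^{\,\nu}\to X_\can$ are universally open, so $W$ surjects onto the fibre product of $b$ and $p_i$.
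Thus $p_i^{-1}(\Sigma)$ is the image of $\Supp r_i^*F$, which does not depend on $i$.
This makes the proper closed subset $\Sigma$ a union of orbits, so it is empty.
Then $F=0$, the divisor $K_X$ is semiample, and $X\to X_\can$ is a crepant morphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor hurwitz}]
In Theorem~\ref{thmB}, the factor $S$ is a point.
Every crepant self-correspondence of $X$ is the image of one of $Y$, so there are only finitely many.
Proposition~\ref{core} now gives the pair $(X_0,\Delta_0)$, and
\[ \sum_Z\deg Z=\frac{(K_X+\Delta)^n}{(K_{X_0}+\Delta_0)^n}. \]
The standard coefficients satisfy the descending chain condition.
So by~\cite[Thm.~1.3]{HMX14}, the denominator is bounded below by a positive constant depending only on $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor kazhdan}]
Being a stable pair and condition~\eqref{A3} of Theorem~\ref{thmA} are both preserved by base change along $\sigma$.
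\end{proof}

\end{document}
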